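\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{conjecture}[dfn]{Conjecture}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\g{{\mathfrak g}}
\def\eps{\epsilon}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\del{\delta}
\def\si{\sigma}
\def\la{\lambda}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Noncoherence of uniform lattices]{Noncoherence of complex-hyperbolic and higher rank uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the Lie algebra of a semisimple Lie group contains $\mathfrak{su}(2,1)$, then each of its uniform lattices has a finitely generated subgroup which is not finitely presented. As a consequence, Kapovich's noncoherence conjecture holds for all uniform lattices in $SU(n,1)$, $n\ge 2$, arithmetic or not, and for all uniform lattices in the simple Lie groups of rank at least two other than $SL(n,\R)$, $n=3,4,5$.
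\end{abstract}

\maketitle

\section{Introduction}

A group is {\em noncoherent} if one of its finitely generated subgroups has no finite presentation. Our subject is the following conjecture of M.~Kapovich \cite{Kap}, which extends an earlier conjecture of D.~Wise about $O(n,1)$.

\begin{conjecture}\label{conj}
Up to local isomorphism, $SL(2,\R)$ and $SL(2,\C)$ are the only semisimple Lie groups without compact factors which contain a coherent lattice.
\end{conjecture}

The proofs of noncoherence in the literature start from some special feature of the lattice. It may contain $F_2\times F_2$, or many hyperbolic $3$-manifold groups \cite{KPV, Kap}, or it may be a lattice in $SU(2,1)$ with positive virtual first Betti number \cite{Kap}. The lattices defined by division algebras of odd prime degree have no subgroups of the first two kinds. In $SU(2,1)$ their congruence subgroups have finite abelianization \cite{Rog}. As far as I know, no lattice of this type in $SU(2,1)$ was known to be noncoherent.

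The argument given here uses nothing about the lattice except cocompactness.

\begin{thm}\label{main}
Let $G$ be a connected semisimple Lie group with finite center, whose Lie algebra has a subalgebra isomorphic to $\mathfrak{su}(2,1)$. Then every uniform lattice in $G$ is noncoherent.
\end{thm}

\begin{cor}\label{ball}
Every uniform lattice in $SU(n,1)$, $n\ge 2$, is noncoherent. In particular, so is the fundamental group of every fake projective plane.
\end{cor}

\begin{cor}\label{simple}
Let $G$ be a connected noncompact simple Lie group with finite center, not locally isomorphic to $SO(n,1)$, $SL(3,\R)$, $SL(4,\R)$ or $SL(5,\R)$. Then every uniform lattice in $G$ is noncoherent.
\end{cor}

This does not settle all of Conjecture \ref{conj}. We prove nothing about the groups excluded in Corollary \ref{simple}, and the method does not apply to non-uniform lattices. In particular, Serre's question on $SL(3,\Z)$ is untouched.

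One group accounts for the noncoherence of all uniform lattices in a given $G$:

\begin{thm}\label{embed}
Let $G$ be as in Theorem \ref{main}, with trivial center. There is a noncoherent convex-cocompact subgroup $K\subset SU(2,1)$ such that every uniform lattice in $G$ contains a copy of a finite index subgroup of $K$.
\end{thm}

In sections \ref{refl}--\ref{graph} we find $K$ inside a right-angled Coxeter group generated by complex reflections. It is a graph of free groups with positive Euler characteristic. To move it into a lattice $\Ga$, we approximate its action on $\Ga\backslash G$ by an action on a finite set. For a free group this can always be done, by a theorem of L.~Bowen \cite{Bow}. The difficulty is to make the approximations of the vertex groups agree on the edge groups; since $\chi(K)>0$, there are more conditions than parameters. We arrange that each edge group crosses many places where a vertex group can be bent, and that two conjugates of edge groups have at most one such place in common. If the bending is random, then each conjugate can correlate the bendings that it sees so as to cancel its own error, without changing the distribution seen by the others. This is done in sections \ref{loops} and \ref{approx}.

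\medskip
{\bf Historical Remarks.} Noncoherent uniform lattices in $SO(4,1)$ were first found by B.~Bowditch and G.~Mess \cite{BM}, building on examples of Kapovich and L.~Potyagailo. The results of \cite{Kap} on arithmetic lattices in $O(n,1)$ became unconditional with I.~Agol's virtual fibering theorem \cite{Agol13}. For lattices of the simplest type in $SU(n,1)$, subgroups with finer finiteness properties were constructed by C.~Llosa Isenrich and P.~Py \cite{LP}.

I took from \cite{Kap} the idea of amalgamating fibered groups along cyclic subgroups transverse to the fibers. The passage from invariant measures to finite sets, and from finite sets to subgroups of $\Ga$, is Bowen's \cite{Bow}. Nonfree subgroups of arbitrary uniform lattices were constructed by different means by J.~Kahn and V.~Markovic \cite{KM} and U.~Hamenst\"adt \cite{Ham}; these are surface groups, and hence coherent. A convex-cocompact subgroup of $PU(2,1)$ generated by complex reflections, with Menger curve limit set and negative Euler characteristic, appears in J.~Granier's thesis \cite{Gra}. Finally, noncoherence of $K$ is deduced from $\chi(K)>0$ by a recent theorem of S.~Fisher and P.~S\'anchez-Peralta \cite{FS}.

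\section{Fibrations, finite quotients and quasiconvexity}\label{prelim}

Finitely generated right-angled Coxeter groups, and hence their subgroups, are virtually RFRS \cite{Agol08}. We use this property only as a hypothesis in the next theorem.

\begin{thm}\label{L2}
1. \cite{FS} A finitely generated virtually RFRS group of rational cohomological dimension $\le 2$ is coherent if and only if its second $L^2$-Betti number $b_2^{(2)}$ vanishes.

2. \cite{JL}, see also \cite{FS}. A two-dimensional Coxeter group is coherent if all its infinite standard subgroups have $\chi\le 0$.

3. \cite{Kie} An infinite finitely generated virtually RFRS group with $b_1^{(2)}=0$ has a finite index subgroup which maps onto $\Z$ with finitely generated kernel.
\end{thm}

Consider a graph without triangles. We identify a set $R$ of vertices with the subgraph it induces, and write $W_R$ for the right-angled Coxeter group on $R$; adjacent generators commute. For finite $R$ put
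$$
f(R)=2|R|-\#\{\text{edges of }R\},\quad\text{so that}\quad \chi(W_R)=1-f(R)/4 .
$$

\begin{dfn}
A set of vertices is {\em sparse} if $f\ge 4$ on all its finite subsets with at least three elements. A finite sparse set $R$ is {\em tight} if $|R|\ge 3$ and $f(R)=4$.
\end{dfn}

\begin{lem}\label{union}
Suppose that tight sets $R', R''$ intersect in two non-adjacent vertices, and that every edge of $R'\cup R''$ lies in $R'$ or in $R''$. Then $R'\cup R''$ is tight.
\end{lem}

\begin{proof}
Let $R\subset R'\cup R''$ lie in neither set and contain $j$ of the two common vertices. Then $f(R)=f(R\cap R')+f(R\cap R'')-2j$. Both intersections have more than $j$ elements, so $f\ge 2+j$ on each. Hence $f(R)\ge 4$, with equality for $R=R'\cup R''$.
\end{proof}

\begin{lem}\label{fiber}
If $R$ is tight, then there are a finite index subgroup $U\subset [W_R,W_R]$ and a homomorphism $\phi:U\to\Z$ with finitely generated free kernel, which is nonzero on the infinite cyclic group $U\cap W_J$ for every pair $J$ of non-adjacent vertices.
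\end{lem}

\begin{proof}
By parts 2 and 1 of Theorem \ref{L2}, $W_R$ is coherent and $b_2^{(2)}(W_R)=0$. Since $\chi(W_R)=0$, also $b_1^{(2)}(W_R)=0$. Part 3 gives $U$ and $\phi$ with finitely generated kernel. We may assume that $U$ lies in the commutator subgroup, which has cohomological dimension $\le 2$. The retraction $W_R\to W_J$ sends $U$ into $[W_J,W_J]\cong\Z$ and is injective on $U\cap W_J$. Finite generation of the kernel is an open condition on rational characters \cite{BNS}, so we can perturb and rescale $\phi$ to make it nonzero on all the groups $U\cap W_J$. Its kernel is finitely presented by coherence. A finitely presented normal subgroup of infinite index in a finitely generated group of cohomological dimension $\le 2$ is free \cite{Bie}.
\end{proof}

A family of subgroups $H_i\subset F$ is {\em malnormal} if $gH_ig^{-1}\cap H_j\ne 1$ implies $i=j$ and $g\in H_i$. The following is a consequence of Wise's Malnormal Special Quotient Theorem \cite{Wise}; see \cite[Theorem 1.4]{She}.

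\begin{thm}\label{msqt}
Let $H_1,\dots,H_k$ be a malnormal family of finitely generated subgroups in a finitely generated free group $F$. There are finite index subgroups $\dot H_i\subset H_i$ such that, for any finite index normal subgroups $H_i'\triangleleft H_i$ contained in $\dot H_i$, some finite index normal subgroup $F'\triangleleft F$ satisfies $F'\cap H_i=H_i'$ for all $i$.
\end{thm}

Statements like the next one are well known, cf.\ \cite{BW}.

\begin{lem}\label{qc}
Let a hyperbolic group $W$ act cocompactly on a tree, with quasiconvex edge stabilizers. Suppose that $H\subset W$ acts cocompactly on a subtree, and that the stabilizers in $H$ of the vertices of this subtree are quasiconvex in $W$. Then $H$ is quasiconvex in $W$.
\end{lem}

\begin{proof}
Here ``near'' means within a bounded distance, independent of the element $h\in H$ considered. Fix a vertex $o$ of the subtree and let $e_1,\dots,e_k$ be the edges of $[o,ho]$. They correspond to uniformly quasiconvex cosets $E_i\subset W$ of edge groups. A geodesic $[1,h]$ passes near each $E_i$, and $\dist(E_i,E_j)$ grows at least linearly with $|i-j|$. Choose $h_i\in H$ with $h_i^{-1}e_i$ in a fixed finite set, and put $h_0=1$, $h_{k+1}=h$. Then $h_i$ is near $E_i$. The elements $h_i^{-1}h_{i+1}$ lie in finitely many cosets of vertex stabilizers of $H$, so the geodesics $[h_i,h_{i+1}]$ stay near $H$.

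Fix a large $q$; we may assume $k>2q$. For $q<i\le k-q$ let $m_i$ be the midpoint of a shortest segment from $E_{i-q}$ to $E_{i+q}$. Both $[1,h]$ and $[h_{i-q},h_{i+q}]$ pass near $m_i$. Thus any two consecutive points of the sequence $1,m_{q+1},\dots,m_{k-q},h$ are near a broken geodesic made of boundedly many consecutive segments $[h_j,h_{j+1}]$. The geodesic between them therefore stays near $H$. These geodesics cover $[1,h]$ up to a bounded error.
\end{proof}

\section{A right-angled reflection group in $SU(2,1)$}\label{refl}

Let $\omega=e^{i\pi/3}$. For $p,p'\in\C$ put $[p,p']=\frac{2}{\sqrt3}\im(\bar pp')$, so that $[1,\omega]=1$. For points $P=(p,h)$, $P'=(p',h')$ of $\C\times\R$ put
$$
k(P,P')=h'-h-[p,p'].
$$
Let $L$ be the graph with vertices $a=(p_a,h_a)\in\Z[\omega]\times\Z$, in which $a,b$ are adjacent when $|p_a-p_b|=1$ and $k(a,b)=0$. We say that $a$ lies {\em over} $p_a$ at {\em height} $h_a$. Thus $L$ is a Cayley graph of a Heisenberg group, and it covers the $1$-skeleton of the triangular tiling. The lift of a closed path gains height equal to the signed number of triangles enclosed. In particular, $L$ has no cycles of length $3$ or $4$. The maps $(p,h)\mapsto(-p,h)$ and $(p,h)\mapsto(p+q,h+[q,p]+l)$, where $q\in\Z[\omega]$, $l\in\Z$, are automorphisms of $L$.

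Give $\C^3$ the hermitian form $\<v,v'\>=v_1\bar v_3'+2v_2\bar v_2'+v_3\bar v_1'$ of signature $(2,1)$, and put
$$
n_a=\left(\tfrac12-|p_a|^2-i\sqrt3\,h_a,\ p_a,\ 1\right).
$$
Then
\begin{equation}\label{gram}
\<n_b,n_a\>=1-|p_a-p_b|^2-i\sqrt3\,k(a,b).
\end{equation}
So the $n_a$ are unit vectors, and those of adjacent vertices are orthogonal. We let $a$ act by the reflection $av=v-2\<v,n_a\>n_a$. The negatives of these reflections define a homomorphism $\rho:W_L\to SU(2,1)$.

\begin{thm}\label{cc}
For every finite $R\subset L$, the restriction of $\rho$ to $W_R$ is faithful and convex-cocompact.
\end{thm}

We use isometric spheres. Represent the points of the closed complex-hyperbolic plane, other than $(1,0,0)$, by vectors $v=(\xi,\zeta,1)$ with $\re\xi\le-|\zeta|^2$. For $P=(p,h)$ put
$$
\del_P(v)=-\xi+|p|^2-2\zeta\bar p-i\sqrt3\,h,\qquad\text{so that}\qquad \re\del_P\ge|\zeta-p|^2 .
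$$
A {\em clique} $\si$ is a vertex or an edge of $L$; we also regard it as an involution in $W_L$. Let $P_\si=(p_\si,h_\si)$ be the average of its vertices, and let $w_\si(v)$ be the third coordinate of $\si v$. For adjacent $a,b$ one computes
\begin{equation}\label{w}
\begin{gathered}
w_a=2\del_{a},\qquad w_{ab}=w_a+w_b-1=4\del_{P_{ab}},\\
w_a=w_b+2-4(\zeta-p_b)(\bar p_a-\bar p_b).
\end{gathered}
\end{equation}
It follows that an edge $\si$ acts on the coordinate $\zeta$ by
\begin{equation}\label{flip}
\zeta-p_\si\ \mapsto\ -(\zeta-p_\si)/w_\si .
\end{equation}
The set $D_\si=\{|w_\si|\le1\}$ is compact. It equals $\{|\del_{P_\si}|\le r_\si^2\}$, where $r_\si^2=1/2$ for a vertex and $r_\si^2=1/4$ for an edge.

\begin{lem}\label{balls}
Let $\si,\tau$ be disjoint cliques which are not two adjacent vertices. If $v\in D_\si\cap D_\tau$, then one of the following holds.

(a) One clique is an edge $ab$, the other is a vertex $c$ adjacent to $b$, and $p_a,p_b,p_c$ span a triangle of the tiling.

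(b) Both are edges, $|p_\si-p_\tau|=1$, and at $v$ we have $w_\si=w_\tau=1$ and $\zeta=(p_\si+p_\tau)/2$.
\end{lem}

\begin{proof}
Put $\Delta=|p_\si-p_\tau|^2$ and $k=k(P_\si,P_\tau)$. Expanding, we get
\begin{multline*}
\Delta+i\sqrt3\,k=\left(|\zeta-p_\si|^2+i\im\del_{P_\si}\right)\\
+\left(|\zeta-p_\tau|^2-i\im\del_{P_\tau}\right)-2\,\overline{(\zeta-p_\si)}\,(\zeta-p_\tau).
\end{multline*}
Hence $|\Delta+i\sqrt3\,k|\le(r_\si+r_\tau)^2$; this is Cygan's triangle inequality \cite{Cyg}. Equality forces $\del_{P_\si}=|\zeta-p_\si|^2=r_\si^2$, the same for $\tau$, and then $k=0$. If $\Delta=0$, the imaginary part of the identity gives $\sqrt3|k|\le 1$. This is impossible, since in that case $k$ is a nonzero integer. Now let $\Delta>0$. Note that $k$ is the average of $k(a,c)$ over $a\in\si$, $c\in\tau$.

For two vertices the bound is $2$. Either $\Delta\ge3$, or $\Delta=1$ and $|k|\ge1$. Both are excluded, the latter by the case of equality.

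For an edge $ab$ and a vertex $c$ the bound is less than $3/2$, so $\Delta$ is $1/4$ or $3/4$. If $\Delta=1/4$, then $c$ lies over $p_a$ or $p_b$ and $|k|\ge1$, which is excluded. If $\Delta=3/4$, then $p_a,p_b,p_c$ span a triangle and the integers $k(a,c)$, $k(b,c)$ differ by $1$. Either one of them vanishes, which is (a), or $|k|\ge3/2$, which is excluded.

For two edges the bound is $1$, so $\Delta$ is $1/4$, $3/4$ or $1$. In the first two cases the projections of the edges have a common endpoint and meet at the angle $\pi/3$ or $2\pi/3$. Then $k=l\pm1/4$, where $l\ne0$ is the difference of heights over this endpoint, and $\sqrt3|k|>1$. If $\Delta=1$ we have equality, which gives (b).
\end{proof}

\begin{lem}\label{ineq}
If $a,b,c$ are as in case (a), then $|w_a|^2+|w_{bc}|^2\ge 1+|w_b|^2$ everywhere.
\end{lem}

\begin{proof}
Let $\theta=(p_c-p_b)/(p_a-p_b)$, so that $|\theta|=1=\theta+\bar\theta$. Define $\al,\be$ by $w_b=\bar\theta+\al$ and $2(\zeta-p_b)(\bar p_a-\bar p_b)=1+\be$. By \eqref{w}, $w_a=\bar\theta+\al-2\be$ and $w_{bc}=1+2(\al-\bar\theta\be)$. Therefore $|w_a|^2+|w_{bc}|^2-1-|w_b|^2$ equals
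$$
2\left(2\re w_b-|1+\be|^2\right)+|\al-2\be|^2+\left(4|\al-\bar\theta\be|^2+2|\be|^2-|\al|^2\right).
$$
The first term is nonnegative because $\re\del_b\ge|\zeta-p_b|^2$, and the last because $|\al|^2\le2|\al-\bar\theta\be|^2+2|\be|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cc}]
Every element of $W_R$ has a normal form $\si_1\cdots\si_n$, where the $\si_i$ are cliques and every letter of $\si_{i+1}$ fails to commute with some letter of $\si_i$. Let $y(v)$ be the modulus of the third coordinate of a vector $v$. The negative vector $v_0=(-1,0,1)$ lies in no $D_\si$. Put $v_i=\si_iv_{i-1}$. We claim that
\begin{equation}\label{grow}
y(\tau v_i)>y(v_i)\quad\text{for every clique }\tau\subset\si_{i+1}.
\end{equation}
This says that $v_i\notin D_\tau$, and it holds for $i=0$. If it holds for $i-1$, then $|w_{\si_i}(v_i)|<1$. By Lemma \ref{balls} and the definition of the normal form, only the case $\si_i=ab$, $\tau=c$ as in (a) remains. Lemma \ref{ineq} at the point $av_{i-1}=bv_i$ reads
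$$
y(v_{i-1})^2+y(cv_i)^2\ge y(av_{i-1})^2+y(v_i)^2 .
$$
By induction $y(av_{i-1})>y(v_{i-1})$, and \eqref{grow} follows. Thus $y(v_i)$ increases strictly and $\rho$ is faithful.

It remains to see that for some $N$ the ratios $y(v_{i+N})/y(v_i)$ are bounded away from $1$. Indeed, then $\|\rho(g)\|$ grows exponentially with the length of $g$, and the orbit map is a quasi-isometric embedding. Suppose this fails for a given $N$. By compactness, there are a normal form $\si_1\cdots\si_N$ and points $v_i=\si_iv_{i-1}$ of the closed complex-hyperbolic plane with $|w_{\si_i}(v_{i-1})|=1$. So $v_i\in D_{\si_i}\cap D_{\si_{i+1}}$ for $1\le i<N$. By Lemma \ref{balls}, $\si_1,\dots,\si_{N-1}$ are edges, and consecutive ones are as in (b). By \eqref{flip}, the points $p_{\si_1},\dots,p_{\si_{N-1}}$ form an arithmetic progression with step of length $1$. Since $R$ is finite, this bounds $N$.
\end{proof}

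\section{Tight subgraphs}\label{tight}

We write $(x,y)$ for $x+y\omega$. Adjacent points of $\Z[\omega]$ differ by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$.

\begin{prop}\label{block}
Let $P=\{x_0\le x\le x_1,\ y_0\le y\le y_1\}$ be a lattice parallelogram with sides of length at least $5$. Every finite subset of $L$ lying over the top, bottom and left sides of $P$ is contained in a tight set lying over $P$.
\end{prop}

\begin{proof}
We may assume $x_0=y_0=0$. Let $\Pi$ consist of $(2,2)$ and of the points of $P$ with $x\le1$, or $y\le1$, or $y\ge y_1-1$. It contains the hexagon
$$
\Pi_0=\{0\le x,y\le3,\ 1\le x+y\le4\},
$$
which has nine boundary vertices, three interior vertices and $24$ edges.

\medskip
1. {\em An orientation.} Orient cyclically the boundary of $\Pi_0$, its interior triangle, and the cycle $(2,0)$, $(2,1)$, $(2,2)$, $(1,2)$, $(0,2)$, $(1,1)$. Orient the other six edges inward. Now $\Pi_0$ is strongly connected and each vertex has two outgoing edges. Reversing a simple directed cycle preserves both properties. If the cycle is clockwise, the reversal increases the sum of $[p,p']$ over the oriented edges $pp'$. So we may assume that all simple directed cycles are counterclockwise.

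The other points of $\Pi$ can be added one at a time, first $(0,0)$ and then along the strips, so that each is adjacent to exactly two earlier points. Orient the new edges toward the earlier points.

Let $L_0\subset L$ be the preimage of $\Pi$, with the induced orientation. It has no directed cycles, since closed directed paths in $\Pi$ gain height. The directed cycles of a strongly connected graph generate its first homology, and a triangle of $\Pi_0$ gains height $1$; so the gains have greatest common divisor $1$. Hence there is $h_0$ such that directed paths lead from any $u\in L_0$ to all vertices over $\Pi_0$ of height $\ge h_u+h_0$.

For finite $R\subset L_0$, the number $f(R)$ counts the edges directed out of $R$. Thus $f$ is bounded on the sets $L_0\cap\{|h|\le l\}$. Also, a nonempty $R$ has a vertex with no incoming edge from $R$. This vertex has valence $\le2$ in $R$, so removing it does not increase $f$. Four vertices of $L$ span a forest. By induction,
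\begin{equation}\label{five}
f(R)\ge5\quad\text{for all finite }R\subset L_0\text{ with }|R|\ge4 .
\end{equation}
In particular, $L_0$ is sparse.

\medskip
2. {\em Large tight sets.} A vertex over $(3,2)$ has exactly three neighbors in $L_0$. Adding it to a set which contains these neighbors lowers $f$ by $1$. Hence there is a finite set $X$ of such vertices which is maximal subject to $L_0\cup X$ being sparse. Let $x\notin X$ be another vertex over $(3,2)$. By maximality, there is a finite $R\subset L_0\cup X$ with $|R|\ge3$ and $f(R\cup\{x\})\le3$. Then $R$ is tight and contains the three neighbors of $x$. These are pairwise non-adjacent, so $|R|\ge4$, and $R$ meets $X$ by \eqref{five}. Moreover, $R$ is connected, because each component has $f\ge2$, with equality only for a single vertex. By taking $x$ far from $X$ we make $R$ as large as we like.

\medskip
3. {\em Conclusion.} We have $f(R\setminus X)\le4+|X|$, so boundedly many edges of $L_0$ are directed out of $R\setminus X$. If $R$ is large, some $u\in R\setminus X$ is far from all of them. Following directed paths from $u$, we see that $R$ contains all vertices over $\Pi_0$ with heights in an arbitrarily long interval. A tight subset of $L_0\cup X$ stays tight when we add a vertex of $L_0$ having at least two neighbors in it. In this way we enlarge $R$ until it contains all vertices over $\Pi$ with heights in a long interval. A vertical translate of $R$ is then as required.
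\end{proof}

From now on, until section \ref{final}, $G$ is as in Theorem \ref{embed}, and $\g$ is its Lie algebra. Since $SL(3,\C)$ is simply connected, the inclusion $\mathfrak{su}(2,1)\subset\g$ integrates to a homomorphism $SU(2,1)\to G$. Its composition with $\rho$ is again denoted $\rho$.

Let $J=\{a,a'\}$ be a pair of non-adjacent vertices. By \eqref{gram}, $|\<n_a,n_{a'}\>|>1$, so $n_a,n_{a'}$ span a plane of signature $(1,1)$. The special unitary group of this plane is a subgroup of $SU(2,1)$ containing $\rho(aa')$. Let $\g_J\subset\g$ be the space of its fixed vectors.

\begin{lem}\label{span}
Fix $y\in\Z$. The spaces $\g_J$, where $J$ lies over the points $(x,y)$ with $x\ge2$, span $\g$.
\end{lem}

\begin{proof}
In suitable linear coordinates $z_1,z_2,z_3$ on $\C^3$, the vertex over $(x,y)$ at height $h$ has $n_a=(x^2+i\sqrt3\,h,x,1)$. This vector lies in the plane $z_1=\la z_2+\mu z_3$ if and only if
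$$
x^2=x\re\la+\re\mu,\qquad \sqrt3\,h=x\im\la+\im\mu .
$$
So real quadruples $(x,h,x',h')$ with $x\ne x'$ give an open set of planes, and the integer ones with $2\le x\le x'-2$ give a set which is dense in the real Zariski topology. The equivariant projection of $\g$ onto the fixed space depends rationally on the plane. Hence the span of our $\g_J$ equals the span of the fixed spaces of all conjugates of $SU(1,1)$ in $SU(2,1)$. This is a submodule, and a complementary submodule has no nonzero $SU(1,1)$-fixed vector. By the branching rule, every irreducible representation of $SL(3,\C)$ has a nonzero $SL(2,\C)$-fixed vector. So the complement is zero.
\end{proof}

We now choose a finite part of $L$. Put
$$
m=100,\qquad d=\dim G,\qquad M=2md+1 .
$$
Divide each of the lists $2,4,\dots,M-1$ and $M+2,M+4,\dots,2M-1$ into $m$ {\em zones} of $d$ consecutive terms. For $1\le i\le2M$ choose a non-adjacent pair $J_i$ over $\{x\ge2,\ y=7i\}$. By Lemma \ref{span} we can choose them one after another so that
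\begin{equation}\label{zone}
\sum_{i\in I}\g_{J_i}=\g\quad\text{for every zone }I .
\end{equation}
Put $J_0=J_{2M+1}=\emptyset$. Let $S=\{s_0,s_1,s_2\}$, where $s_k$ is a vertex over $(0,7kM+3)$.

Fix $l\ge6$ larger than all $x$-coordinates of the $J_i$. For $0\le i\le2M$, Proposition \ref{block} gives a tight set over the parallelogram
$$
\{1\le x\le l,\ 7i+1\le y\le7i+6\}
$$
which contains every neighbor of $S\cup J_i\cup J_{i+1}$ lying over this parallelogram. Let $B_i$ be its union with $J_i\cup J_{i+1}$, and let $B=\bigcup B_i$. Each vertex of $J_i\cup J_{i+1}$ has two neighbors in $B_i$, and $B_{i-1}\cap B_i=J_i$. A path with three vertices is tight, so Lemma \ref{union} shows that the $B_i$, and then $B$, are tight. Similarly, using the symmetry $p\mapsto-p$, choose a tight set $A$ over the half-plane $x\le-1$ which contains all neighbors of $S$ over that half-plane.

Each $s\in S$ has two neighbors in $A$ and two in $B$, and no edge joins $A$ to $B$. Therefore
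\begin{equation}\label{W}
W:=W_{A\cup B\cup S}=W_{A\cup S}*_{W_S}W_{B\cup S}.
\end{equation}
By Theorem \ref{cc}, $W$ is hyperbolic. Its standard subgroups are quasiconvex. Let $C\subset W_S=\Z_2*\Z_2*\Z_2$ be the subgroup of elements of even length; it is free of rank two.

\section{A graph of free groups}\label{graph}

Let $Q$ be $A$ or $B$. We first construct a free subgroup $F_Q\subset W_{Q\cup S}$ of finite rank containing infinitely many conjugates of $C$.

The group $W_{Q\cup S}$ is the fundamental group of a finite tree of groups $\Theta$. For $Q=B$ start with the segment having vertex groups $W_{B_i}$ and edge groups $W_{J_i}$. For $Q=A$ start with a single vertex $W_A$. In both cases attach, for each $s\in S$, an edge with group $W_{J_s}$ ending at a leaf with group $W_{J_s}\times\<s\>$; here $J_s$ is the pair of neighbors of $s$ in $Q$. The pairs which label different edges of $\Theta$ are disjoint.

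Regard $\Theta$ as a fundamental domain in the Bass--Serre tree, and put $\Sigma=W_S\Theta$. This is a subtree on which $C$ acts freely, and $\Sigma/C$ is the double of $\Theta$ along its three leaves.

Take $U\subset W_Q$ and $\phi$ from Lemma \ref{fiber}. To a vertex or edge $c\xi$ of $\Sigma$, where $c\in W_S$ and $\xi\subset\Theta$, assign the group $c(U\cap\operatorname{Stab}\xi)c^{-1}$. This is well defined at the leaves, since $s$ centralizes $W_{J_s}$. We get a graph of groups over $\Sigma/C$; let $N$ be its fundamental group and $T$ its Bass--Serre tree. The natural map from $T$ to the tree of $W_{Q\cup S}$ is locally injective, and the vertex groups embed. So $N\subset W_{Q\cup S}$ and $T=N\Sigma$. The vertices of $T$ coming from leaves have valence two, and from now on we erase them.

\begin{lem}\label{overlap}
If $g\in N$ and the trees $\Sigma$, $g\Sigma$ have two common edges, then $g\in C$. In particular, $N\cap W_S=C$.
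\end{lem}

\begin{proof}
There are two adjacent common edges $e,e'$. Since $T/N=\Sigma/C$, after multiplying $g$ on the right by an element of $C$ we may assume that it fixes $e$. Distinct edges of $\Sigma$ at a vertex lie in distinct $N$-orbits, so $g$ also fixes $e'$. Hence $g$ is conjugate into $W_J\cap W_{J'}=1$, where $J,J'$ are disjoint pairs.
\end{proof}

Define $\phi:N\to\Z$ by $\phi(cuc^{-1})=\phi(u)$ on the vertex groups and $\phi(C)=0$. Let $F$ be its kernel. Since $\phi$ is injective on the edge groups, $F$ acts on $T$ cocompactly and with trivial edge stabilizers. The vertex stabilizers are isomorphic to vertex stabilizers of $\ker(\phi:U\to\Z)$. The latter is a finitely generated free group acting with cyclic edge stabilizers, so they are finitely generated and free. Thus $F$ is a free group of finite rank.

Choose $t\in N$ with $\phi(t)\ne0$. We add the subscript $A$ or $B$ to $N,F,t$ when necessary. Fix an integer
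\begin{equation}\label{n}
n>2\,|\chi(F_A)+\chi(F_B)| .
\end{equation}
The subtrees $gt^j\Sigma\subset T$, where $g\in F$ and $0\le j<n$, will be called {\em sheets}. By Lemma \ref{overlap}, distinct sheets share at most one edge. The sheets $t^j\Sigma$ lie in distinct $F$-orbits, and their stabilizers $t^jCt^{-j}\subset F$ act freely on $T$. Hence these $n$ stabilizers, together with representatives of the vertex stabilizers of $F$, form a malnormal family in $F$.

For $c\in C$ put $\al_j(c)=t_A^jct_A^{-j}$ and $\be_j(c)=t_B^jct_B^{-j}$. Let
$$
\hat K=\<F_A,F_B,\tau_0,\dots,\tau_{n-1}\mid\tau_0=1,\ \al_j(c)\tau_j=\tau_j\be_j(c)\>
$$
be the fundamental group of the graph of groups with two vertices and $n$ edges. The assignment $\tau_j\mapsto t_A^jt_B^{-j}$ embeds $\hat K$ in $W$. Indeed, consider the induced map to the Bass--Serre tree of \eqref{W}. It sends the edge $g\al_j(C)$ at the vertex $F_A$ to $gt_A^jW_S$. Since $N_A\cap W_S=C$, distinct edges have distinct images; the same holds at $F_B$.

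The group $\hat K$ has positive Euler characteristic, but it contains fibers and is not quasiconvex. We repair this by cutting.

\begin{prop}\label{K}
The group $\hat K$ has a noncoherent subgroup $K$ which is quasiconvex in $W$.
\end{prop}

\begin{proof}
Apply Theorem \ref{msqt} to the above malnormal families in $F_A$ and $F_B$. Choose a finite index subgroup $C'\triangleleft C$ such that all $\al_j(C')$, $\be_j(C')$ lie in the subgroups $\dot H_i$ which it provides.

Work on one side. Let $\Delta$ be the graph $T/F$ with a rose attached at each vertex, representing its stabilizer; thus $\pi_1\Delta=F$. Represent the groups $t^jCt^{-j}$ by immersions of finite graphs $\Delta_j\to\Delta$, having $b$ edges altogether. By Theorem \ref{msqt}, there are finite regular covers $\tilde\Delta\to\Delta$ in which all elevations of the $\Delta_j$ correspond to $C'$, while the preimages of the roses have arbitrarily large girth. Let $D$ denote the degree. We claim that for large girth one can delete at most $D/(2b[C:C'])$ edges from $\tilde\Delta$ so that every remaining component has quasiconvex fundamental group.

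Fix a small $p>0$. Call a reduced word of length $l$ in one of the roses {\em short} if it represents an element of length $\le\eps l$ in $W$. The groups of the roses embed in $W$, so there are at most $\kappa e^{\kappa\eps l}$ such words, for a constant $\kappa$. Choose $\eps>0$ and then $l_0$ so that
$$
\sum_{l\ge l_0}\kappa e^{\kappa\eps l}(1-p)^l<p .
$$
By the local-to-global principle, there is $l_1$ such that reduced words with no short subwords of length in $[l_0,l_1]$ are uniform quasigeodesics in $W$. Take the girth larger than $l_1$. Delete each edge over the roses independently with probability $p$. Then delete one edge from each surviving path that reads a short word of length in $[l_0,l_1]$. Such a path has distinct edges, so the expected number of deleted edges is at most $pD(1+\#\{\text{edges of }\Delta\})$. For small $p$, some outcome meets our bound. What remains over the roses has quasiconvex fundamental groups, and the claim follows from Lemma \ref{qc}, applied in $W_{Q\cup S}$.

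Each $\Delta_j$ has $D/[C:C']$ elevations, and an edge of $\tilde\Delta$ meets at most $b$ elevations. So for each $j$ at least half of them survive. Take several disjoint copies on each side, so that both sides have the same total degree $D$, divisible by $2[C:C']$. For each $j$ select $D/(2[C:C'])$ surviving elevations on each side and pair them up. Join the members of each pair by an edge space with group $C'$, covering the $j$-th edge space of $\hat K$. Discard the vertex spaces which contain no selected elevation.

The result is a finite $2$-complex with aspherical components. Their fundamental groups embed in $\hat K$, since the maps of Bass--Serre trees are locally injective. A subgraph of $\tilde\Delta$ has Euler characteristic at least $\chi(\tilde\Delta)$, and $\chi(C')=-[C:C']$. So our complex has Euler characteristic at least
$$
D\chi(F_A)+D\chi(F_B)+nD/2,
$$
which is positive by \eqref{n}. Let $K$ be the fundamental group of a component with $\chi>0$. It is infinite, so $b_2^{(2)}(K)\ge\chi(K)>0$, and $K$ is noncoherent by Theorem \ref{L2}. It is quasiconvex by Lemma \ref{qc}, applied to \eqref{W}.
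\end{proof}

\section{Random loops in $\Ga\backslash G$}\label{loops}

Fix a uniform lattice $\Ga\subset G$ and a left-invariant Riemannian metric on $G$. The group $G$ acts on the right on the closed manifold $Z=\Ga\backslash G$, preserving the volume, which we normalize to be $1$. In this section and the next, actions on $Z$, on finite sets and on spaces of labelings are right actions.

We begin with Bowen's counting argument \cite[\S2]{Bow}, in the form that we need.

\begin{lem}\label{bowen}
Let a finitely generated free group $F$ act on a probability space, preserving the measure. Let $\pi$ be a measurable map from this space to a finite set, and let $\Omega\subset F$ be finite. Then there is a nonempty finite $F$-set $Y$ with a map $\pi$ to the same finite set, such that every pattern $(\pi(yg))_{g\in\Omega}$, $y\in Y$, has positive probability in the original space. Any given linear equations with rational coefficients satisfied by the probabilities of patterns can be required of their frequencies in $Y$.
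\end{lem}

\begin{proof}
We may assume that $\Omega$ is a ball with respect to a basis of $F$. For each basis element $g$, consider the joint distribution of the patterns at $y$ and $yg$. Both its marginals equal the distribution of the pattern at $y$. These conditions and the given equations form a finite rational linear system. It has a nonnegative real solution, hence a nonnegative rational one with the same support. Clear the denominators, take the indicated number of copies of each pattern, and let $g$ permute them with the indicated numbers of transitions.
\end{proof}

We will have to keep track of a homological invariant, a version of the mass flow of \cite{Fat}. Choose a bounded Borel section $z\mapsto\tilde z$ of $G\to Z$, and define $\ga(z,g)\in\Ga$ by $\tilde zg=\ga(z,g)\,\widetilde{zg}$. The {\em flux} of a compactly supported finite measure on the set of {\em moves} $(z,g)\in Z\times G$ is the integral of $[\ga(z,g)]\in H_1(\Ga,\R)$. If $z$ and $zg$ have the same distribution, the flux does not depend on the section. Since $\ga(z,gg')=\ga(z,g)\ga(zg,g')$, flux is additive under composition of random moves. In particular, for uniformly distributed $z$ and constant $g$ the flux is a homomorphism from $G$ to an abelian group, and so it vanishes. The same argument in the universal cover of $G$ shows that $\pi_1G$ has zero image in $H_1(Z,\R)$. Thus $H_1(Z,\R)=H_1(\Ga,\R)$.

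A {\em kernel} is a bounded nonnegative measurable function on $Z\times Z$ with both marginals equal to $1$. If $z'$ is close to $zg_0$ on its support, for a specified $g_0$, then $z'=zg$ for a unique $g$ close to $g_0$; so the kernel has a flux. If $X$ is a partition of $Z$ into small sets of equal volume, called {\em cells}, then we regard doubly stochastic matrices on $X$, and in particular permutations of $X$, as kernels which are constant on products of cells. The identity matrix has zero flux, as one sees by taking a section which lifts each cell isometrically.

The next lemma is a variant of P.~Lax's approximation theorem \cite{Lax}.

\begin{lem}\label{lax}
Let $F$ be a free group with a finite basis, $\rho:F\to G$ a homomorphism, and $\del>0$. There are a partition $X$ of $Z$ into cells of equal volume and diameter $<\del$, and an action of $F$ on $X$, such that for each basis element $g$ the cell $xg$ lies within $\del$ of $x\rho(g)$, and the permutation $g$ has zero flux.
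\end{lem}

\begin{proof}
Start with a much finer partition $X_0$ into cells of equal volume, and a section lifting each cell isometrically. For a basis element $g$, the element $\ga(z,\rho(g))$ depends only on the cells of $z$ and $z\rho(g)$. So vanishing of the flux is a system of rational linear equations on the joint distribution of these two cells. Apply Lemma \ref{bowen} to the map $Z\to X_0$, keeping these equations and the uniform distribution on $X_0$. We obtain an $F$-set $X$ and a map $X\to X_0$ with fibers of equal size. Divide each cell of $X_0$ into parts of equal volume indexed by its fiber.
\end{proof}

A probability density $p$ on $G$ supported near $1$ defines a kernel $(z,zg)\mapsto p(g)$, also denoted $p$. Recall that $m=100$.

\begin{prop}\label{loop}
For every sufficiently small $r>0$ there are $\eta>0$ and a smooth probability density $p$, supported in the closed $2r$-ball about $1\in G$, with the following property. Let $P_1,\dots,P_m$ be kernels with zero flux, supported in $\{\dist\le3r\}$, such that $|P_i-p|<\eta$. Then there is a probability measure on $Z^m$ for which $(z_i,z_{i+1})$ has density $P_i$ for every $i$ mod $m$.
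\end{prop}

\begin{proof}
We call the distributions of the pairs $(z_i,z_{i+1})$ the {\em sides} of a signed measure on $Z^m$.

\medskip
1. {\em A model.} Let $\psi$ be a smooth probability density which is positive exactly on the open $r$-ball. Put $z_i=zu_i$, where $z$ is uniform and the $u_i$ are independent with density $\psi$. All sides of this measure equal $p(g)=\int\psi(u)\psi(ug)\,du$.

For small $\theta>0$, replace $\psi$ by $(1-\theta)\max(\psi-\theta,0)$. We get a measure $\Phi$ whose sides equal a function $p'\le(1-\theta)p$, with compact support in $\{p>0\}$. As $\theta\to0$, $p'\to p$ uniformly. On the tuples of diameter $\le r/2$ the density of $\Phi$ is at least some $c>0$ independent of $\theta$. By choosing $\theta$ and then $\eta$ small, we make the errors $E_i=P_i-p'$ nonnegative and uniformly as small as we wish. They have zero flux, and all their marginals equal the same constant.

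\medskip
2. {\em Shortening the errors.} Fix a finite partition of $Z$ into {\em boxes} of positive volume and diameter $<r/100$, and a section lifting each box isometrically. Constants below may depend on the boxes, but not on $\theta$ or $\eta$. Call two boxes {\em neighbors} if their union has diameter $<r/10$. Any two boxes at distance $\le3r$ can be joined by a chain of $m-1$ steps between neighbors; fix such chains.

Let $\Psi_i$ be the measure for which $(z_i,z_{i+1})$ has density $E_i$, and the other coordinates are independent and uniform in the successive boxes of the chain from $z_{i+1}$ back to $z_i$. The sides of $\Psi=\sum\Psi_i$ have the form $E_i+e_i$, where the $e_i$ are supported on pairs of neighbors and $\|e_i\|_\infty\le\text{const}\cdot\max_j\|E_j\|_\infty$. The functions $e_{i-1}$ and $e_i$ have the same marginal in $z_i$. The sum of the fluxes of the $e_i$ is zero, because $\Psi$ is carried by small closed loops.

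\medskip
3. {\em Removing the errors.} We claim that the $e_i$ are the sides of a signed density $\Xi$, supported on tuples of diameter $\le r/2$, with $\|\Xi\|_\infty\le\text{const}\cdot\max\|e_i\|_\infty$. Granting this, for small errors we have $|\Xi|\le c$, and $\Phi+\Psi-\Xi$ is the required measure.

On each product of two boxes, split $e_i$ into four parts, each of which is either constant or of mean zero in each variable. Extend a part which has mean zero in both variables to $Z^m$ by making the other coordinates independent and uniform in the box of $z_i$. All other sides of this extension vanish.

Next take the parts of $e_{i-1}$ and of $e_i$ which have mean zero in $z_i$ and are constant in the other variable. Extend them in the same way, using the box of $z_i$. From the sum of the two extensions subtract the similar extension of their common marginal in $z_i$. The result has the two required sides, and its other sides vanish.

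We are left with matrices $e_i(b,b')$ indexed by neighboring boxes, with matching marginals and zero total flux. They range over a finite-dimensional space, so the norm bound is automatic once $\Xi$ is shown to exist. By subtracting multiples of the tuples of boxes $(b,\dots,b,b',\dots,b')$ we make $e_1,\dots,e_{m-1}$ diagonal. They are then equal, and by subtracting constant tuples we make them zero. Now $e_m$ has zero row and column sums. Choose a point in each box and replace each pair $(b,b')$ by the short geodesic between the chosen points. This turns $e_m$ into a real $1$-cycle in $Z$. Its homology class is the flux, so it bounds. Subdivide a bounding chain finely and replace each vertex by its box. This expresses $e_m$ as a linear combination of matrices
$$
(b,b')+(b',b'')-(b,b''),\qquad\operatorname{diam}(b\cup b'\cup b'')\le r/2 .
$$
Subtract $(b',b')$ from each of them; it becomes $(b-b')\otimes(b'-b'')$. The combination changes by a diagonal matrix with zero row sums, so it is still $e_m$. Each of the new terms has zero marginal in both variables, and we extend it by making the other coordinates uniform in $b$.
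\end{proof}

\section{An approximation theorem}\label{approx}

\begin{thm}\label{finite}
For every $\eps>0$ and every finite subset $\Omega\subset\hat K$, there are a nonempty finite $\hat K$-set $Y$ and a map $z:Y\to Z$ such that
$$
\dist\big(z(yg),\,z(y)\rho(g)\big)<\eps\quad\text{for all }y\in Y,\ g\in\Omega .
$$
\end{thm}

The small overlap of the sheets enters through the following lemma. A {\em labeling} of a tree is a map from its vertex set to a fixed finite set $X$.

\begin{lem}\label{glue}
Let $\mu$ be a Markov measure on the labelings of a countable tree $T$. Consider a countable family of subtrees $\si\subset T$, any two of which share at most one edge. Suppose that each carries a probability measure $\nu_\si$ on its labelings, which agrees with $\mu$ on the star in $\si$ of each vertex of $\si$. Then there is a probability measure $\nu$ on the labelings of $T$ which agrees with $\nu_\si$ on each $\si$ and with $\mu$ on each edge, and which is invariant under all symmetries of these data.
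\end{lem}

\begin{proof}
For a vertex $v$ form a random object $\mathcal O_v$ as follows. Label the star of $v$ in $T$ according to $\mu$. Then, independently for each $\si\ni v$, extend the labels on the star in $\si$ to a labeling $x_\si$ of $\si$, using the conditional measure of $\nu_\si$. For an edge $e$ at $v$, let $\mathcal O_e$ consist of the labels of the ends of $e$ and of the $x_\si$ with $\si\supset e$.

The subtrees containing $e$ have no other common edge at $v$. By the Markov property, the labelings of their stars are independent given the labels on $e$. Hence, given these labels, the $x_\si$ with $\si\supset e$ are independent, and each has the conditional law of $\nu_\si$. This description of $\mathcal O_e$ is the same from both ends of $e$.

Since $T$ is a tree, there is a unique joint law of all the $\mathcal O_v$ in which the two versions of each $\mathcal O_e$ coincide, and the two sides of $e$ are independent given $\mathcal O_e$. The labels of the vertices define a labeling $x$ of $T$. The labeling $x_\si$ is the same at all vertices $v\in\si$ and takes the value $x(v)$ at $v$. So $x|_\si=x_\si$. Let $\nu$ be the law of $x$.
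\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
It suffices to treat the set $\Omega$ consisting of bases of $F_A$, $F_B$ and of the $\tau_j$. Below $\Theta,\Sigma,T,N,t$ refer to the side $B$. There are three small parameters, chosen in this order: the radius $r$ in Proposition \ref{loop}; the support of a smooth probability density $\varkappa$ near $1\in G$; and $\del$. Let $X$ be the partition given by Lemma \ref{lax} for $\del$ and the free group
$$
F_A*F_B*\<\tau_1\>*\dots*\<\tau_{n-1}\>.
$$
The relations of $\hat K$ hold on $X$ only approximately. We will keep the action of $F_A$ and change that of $F_B$. Let $F_B$ act on the labelings $x$ of $T$ by elements of $X$, by the rule
$$
(x\cdot g)(v)=x(gv)\,g .
$$

\medskip
1. {\em Random bending.} Call an edge of $T$ {\em active} if it is an $N$-translate of an edge of $\Theta$ labeled $J_i$, with $i$ in a zone. Orient these edges in the direction of increasing $i$. No two active edges of a sheet are adjacent. Let $G_e$ be the centralizer in $G$ of the $\rho$-image of the stabilizer of $e$ in $N$.

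Let $e_1,\dots,e_d\subset\Theta$ form a zone. By \eqref{zone}, the multiplication map $G_{e_1}\times\dots\times G_{e_d}\to G$ is a submersion near the identity. So for small $r$ the density $p$ of Proposition \ref{loop} is the image of a smooth probability density $\la$ on this product, whose support shrinks to the identity as $r\to0$. Let $\la_{e_i}$ be its marginals. Transport $\la$ and the $\la_{e_i}$ to all $N$-translates by conjugation. The measure $\la_e$ so obtained depends only on $e$, because the stabilizer of $e$ centralizes $G_e$.

Choose representatives $e$ of the finitely many $F_B$-orbits of active edges. For $\zeta\in G_e$ let $P_e^\zeta(x,x')$ be the probability that $z\zeta u\in x'$, where $z$ is uniform in the cell $x$ and $u$ is independent with density $\varkappa$. Since $F_B$ acts freely on the edges, we can extend this definition by
$$
P_{ge}^{\rho(g)\zeta\rho(g)^{-1}}(x,x')=P_e^\zeta(xg,x'g),\qquad g\in F_B .
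$$
These matrices are doubly stochastic. Put $P_e=\int P_e^\zeta\,d\la_e(\zeta)$ if $e$ is active, and let $P_e$ be the identity otherwise. Let $\mu$ be the Markov measure on the labelings of $T$ with uniform marginals and transition matrices $P_e$. It is $F_B$-invariant.

\medskip
2. {\em Cancelling the error along a segment.} Consider the two segments of $\Theta$ formed by the edges $J_1,\dots,J_M$ and $J_{M+1},\dots,J_{2M}$. The complement of their interiors in $\Sigma/C$ is a tree. Therefore, if we remove the interiors of their $t^jC$-translates from the sheet $t^j\Sigma$, the remaining components are finite trees without active edges, permuted simply transitively by $\be_j(C)$. Choose one of them, $O_j$, and a vertex $o_j\in O_j$.

Exactly two of the removed segments start in $O_j$, one from each orbit. Take one of them. It is the translate of a segment of $\Theta$ by some $g_0\in N$, and it ends in $\be_j(c)O_j$ for some $c\in C$. Put
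$$
q=\tau_j^{-1}\al_j(c)\,\tau_j\,\be_j(c)^{-1}.
$$
Since $\rho(q)=1$, this permutation of $X$ tends uniformly to the identity as $\del\to0$. It has zero flux.

Let $e_1,\dots,e_d$ be the $i$-th zone of our segment. Define a random path in $X$ as follows. Choose $(\zeta_1,\dots,\zeta_d)$ according to $\la$, choose an independent uniform starting point, and make steps with the matrices $P_{e_k}^{\zeta_k}$. These are doubly stochastic, so the two ends of the $k$-th step have the same joint law as the ends of $e_k$ have under $\mu$. The ends of the whole path are related by the matrix
$$
P_i=\int P_{e_1}^{\zeta_1}\cdots P_{e_d}^{\zeta_d}\,d\la .
$$
It has zero flux, being an average of compositions of right translations, identity matrices and permutations of zero flux.

Change coordinates on $Z$ by $z\mapsto z\rho(g_0)$; this preserves volume and flux, and moves the zone back to $\Theta$. As $\del\to0$, the kernel $P_i$ converges uniformly to the density of $\zeta_1u_1\cdots\zeta_du_d$, where the $u_k$ are independent and distributed as fixed conjugates of $\varkappa$. For fixed $u_k$ close to $1$, the map $(\zeta_k)\mapsto\zeta_1u_1\cdots\zeta_du_d$ is a submersion on the support of $\la$, smoothly close to the multiplication map. So this density converges uniformly to $p$ as the support of $\varkappa$ shrinks. The supports eventually lie in $\{\dist<3r\}$.

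There are only $2n$ segments to consider. We may therefore assume that for each of them Proposition \ref{loop} applies to $P_1,\dots,P_{m-1},P_mq^{-1}$. Passing to cells, we get random $x_0,\dots,x_m\in X$ such that $x_0$ is uniform, $x_{i-1}$ and $x_i$ are related by $P_i$, and
$$
x_m=x_0\,q .
$$
Fill in each zone by the random path above, conditioned on its ends, and keep the label constant across inactive edges. This is a random labeling of the segment which agrees with $\mu$ on each edge, and whose ends differ exactly by $q$.

\medskip
3. {\em Measures on the sheets.} We label $t^j\Sigma$ as follows. Choose $\xi\in X$ uniformly, and for each $c\in C$ give all vertices of $\be_j(c)O_j$ the label
$$
\xi\,\al_j(c)\,\tau_j\,\be_j(c)^{-1}.
$$
The action of $\be_j(c')$ on these labels replaces $\xi$ by $\xi\al_j(c')$. Given $\xi$, fill in the removed segments independently, using the conditional laws from step 2 and their $\be_j(C)$-translates. The resulting measure is $\be_j(C)$-invariant. Transport it by $F_B$ to get a measure $\nu_\si$ on each sheet $\si$. It agrees with $\mu$ on edges. It also agrees with $\mu$ on stars, since a star in $\si$ has at most one active edge.

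Let $\nu$ be the $F_B$-invariant measure given by Lemma \ref{glue}, and put $\pi_j(x)=x(o_j)\tau_j^{-1}$. Then each $\pi_j$ is uniformly distributed on $X$, and $\nu$-almost surely:

\smallskip
(i) $\pi_j(x\cdot\be_j(c))=\pi_j(x)\,\al_j(c)$ for $c\in C$;

(ii) $\pi_0(x\cdot g)$ is close to $\pi_0(x)\rho(g)$ for $g$ in the basis of $F_B$;

(iii) $\pi_0(x)$ is close to $\pi_j(x)\rho(\tau_j)$.

\smallskip\noindent
Here ``close'' means as close as we wish, for small parameters. To see (ii) and (iii), note that $\pi_0(x\cdot g)=x(go_0)g$ and $\pi_j(x)\tau_j=x(o_j)$. The vertices $go_0$ and $o_j$ are joined to $o_0$ by a fixed finite set of edges, and across each of them the label moves only slightly.

\medskip
4. {\em Finite sets.} It suffices to impose (i) for two generators of $C$. So Lemma \ref{bowen} gives a finite $F_B$-set $Y_0$ with maps $\pi_j:Y_0\to X$ which have fibers of constant size and satisfy (i)--(iii).

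By Theorem \ref{msqt}, there are a finite index subgroup $C''\triangleleft C$ and finite quotients $\bar F_A,\bar F_B$ of $F_A,F_B$ with the following properties: $C''$ is the kernel of each of the maps $\al_j:C\to\bar F_A$ and $\be_j:C\to\bar F_B$; all $\al_j(C'')$ act trivially on $X$; and all $\be_j(C'')$ act trivially on $Y_0$. Let $X'$ and $Y$ be disjoint unions of copies of $X\times\bar F_A$ and of $Y_0\times\bar F_B$, with the diagonal actions and with $|X'|=|Y|$.

Fix $j$. Through $\al_j$ and $\be_j$, both $X'$ and $Y$ are free $C/C''$-sets. The projection $X'\to X$ and the map $\pi_j:Y\to X$ are equivariant, and all their fibers have the same size. Hence there is a $C$-equivariant bijection $\tau_j:X'\to Y$ commuting with these maps. Identify $X'$ with $Y$ by $\tau_0$. Now $F_A$, $F_B$ and the $\tau_j$ act on $Y$, and the relations of $\hat K$ hold.

Let $z(y)$ be a point of the cell $\pi_0(y)$. The required estimate holds for the basis of $F_A$ by the choice of $X$, and for the basis of $F_B$ by (ii). For $\tau_j$ it follows from (iii), since $\pi_j(y\tau_j)=\pi_0(y)$.
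\end{proof}

\section{Proof of noncoherence of uniform lattices}\label{final}

\begin{proof}[Proof of Theorem \ref{embed}]
Let $K\subset\hat K$ be the group of Proposition \ref{K}. It is torsion-free, finitely presented, and independent of $\Ga$. By Theorem \ref{cc}, it is convex-cocompact in $SU(2,1)$. Apply Theorem \ref{finite} to a finite symmetric generating set $\Omega$ of $K$ and a small $\eps$.

For $y\in Y$ and $g\in\Omega$ there is a unique $\rho'(y,g)\in G$ close to $\rho(g)$ with $z(yg)=z(y)\rho'(y,g)$. The product of these elements along a defining relator of $K$ is close to $1$ and fixes a point of $Z$. Since $\Ga$ is discrete and cocompact, it equals $1$. So $\rho'$ extends to a cocycle $Y\times K\to G$. Its restriction to the stabilizer $K_y$ of a point $y$ is a homomorphism to the stabilizer of $z(y)$, which is a conjugate of $\Ga$. We check that it is injective for small $\eps$, by the usual cone argument.

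On a suitable exterior power of $\g$, the split torus of $SU(2,1)$ has a simple positive top weight. Choose an inner product there which is invariant under the maximal compact subgroup of $SU(2,1)$ and makes this torus self-adjoint. For $g\in SU(2,1)$, the number $\log\|g\|$ is then proportional to the displacement of the base point of the complex-hyperbolic plane. As $g\to\infty$, the operator $g/\|g\|$ approaches the set of operators of rank one.

Cut a geodesic word in $K$ of length $\ge l$ into blocks of lengths between $l$ and $2l$. Let $g_1,\dots,g_k$ be their images under $\rho$, and let $g_1',\dots,g_k'$ be the corresponding values of the cocycle. By the Morse lemma, $\|g_ig_{i+1}\|\ge c\|g_i\|\|g_{i+1}\|$, where $0<c<1$ does not depend on $l$. Take $l$ so large that $\|g_i\|\ge8/c$ and $g_i/\|g_i\|$ is within $c^2/100$ of an operator $\<\cdot,v_i\>u_i$, with unit vectors $u_i,v_i$. Then $|\<u_{i+1},v_i\>|\ge3c/4$. Take $\eps$ so small that $g_i'/\|g_i\|$ is within $c^2/50$ of the same operator. Put $u_{k+1}=v_k$. If $\|w\|\le c/4$, then
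$$
g_i'(u_{i+1}+w)=a(u_i+w'),\quad\text{where }|a|\ge c\|g_i\|/2\ge4,\ \ \|w'\|\le c/4 .
$$
Hence $\|g_1'\cdots g_k'\|\ge3$. So the kernel of our homomorphism consists of elements of length $<l$. It is finite, and therefore trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Noncoherence passes to finite index subgroups, to overgroups, and to extensions with finite kernel. It remains to apply Theorem \ref{embed} to the image of the lattice in the adjoint group.
\end{proof}

\section{Lattices in simple Lie groups}\label{list}

Corollary \ref{ball} is immediate; fake projective planes are compact ball quotients by Yau's theorem.

\begin{proof}[Proof of Corollary \ref{simple}]
The algebra $\mathfrak{su}(2,1)$ embeds in each of
$$
\mathfrak{sl}(3,\C),\quad\mathfrak{so}(4,2),\quad\mathfrak{sp}(6,\R),\quad\mathfrak{sp}(2,1),\quad\mathfrak{so}^*(6)=\mathfrak{su}(3,1),\quad\mathfrak g_{2(2)} .
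$$
The first of these lies in $\mathfrak{sl}(6,\R)$, in $\mathfrak{sl}(3,\mathbf H)$, and in every complex simple Lie algebra not of type $A_1$ or $B_2$. Both noncompact real forms of $F_4$ contain $\mathfrak{sp}(2,1)$, and every noncompact real form of $E_6$, $E_7$ or $E_8$ contains one of these two. By the classification and the obvious inclusions within each classical series, Theorem \ref{main} covers all noncompact simple Lie algebras except
$$
\mathfrak{so}(n,1),\qquad\mathfrak{sl}(n,\R)\ \ (n=3,4,5),\qquad\mathfrak{so}(3,2),\qquad\mathfrak{so}(5,\C).
$$

The last two are handled by a standard argument. By Margulis' arithmeticity theorem, a lattice is commensurable to the integral orthogonal group of a quadratic form in five variables over a number field. We scale the form so that at each real place it is positive definite or has signature $(3,2)$. Its determinant is then totally positive, and by the Hasse--Minkowski theorem the form represents it. The orthogonal complement of a representing vector is a quaternary form of square determinant. Its spin group is $SL_1(D)\times SL_1(D)$, for a quaternion algebra $D$ which splits at the noncompact place. So the lattice contains $F_2\times F_2$, which is noncoherent.
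\end{proof}

\end{document}
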